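# The Bochi–Viana dichotomy for smooth complex quasi-periodic cocycles with three or more frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a $C^\infty$ cocycle with values in $GL(d,\mathbb C)$ or $SL(d,\mathbb C)$, over a Diophantine translation of a torus of dimension at least three. The matrix size and the homotopy class are arbitrary.

We show that if the Lyapunov spectrum has a gap which does not come from a dominated splitting, then arbitrarily $C^\infty$-small perturbations lower the sum of the exponents above the gap by a fixed fraction of that gap. It follows that the spectrum is continuous at $A$ exactly when the Oseledets splitting is trivial or dominated, and that this alternative is $C^\infty$-generic.

## 1. Introduction

Consider a translation of $\mathbb T^\nu=\mathbb R^\nu/\mathbb Z^\nu$ by a vector $\omega$, and a map $A:\mathbb T^\nu\to GL(d,\mathbb C)$, $d\ge2$. They define the cocycle
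$$(\theta,v)\mapsto(\theta+\omega,A(\theta)v),\qquad A^n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta).$$
Its Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ are determined by the sums
$$L_k(A)=\lambda_1+\dots+\lambda_k=\inf_n\frac1n\int\log\|\wedge^kA^n(\theta)\|\,d\theta ,$$
each of which is upper semicontinuous in $A$.

The cocycle is *$k$-dominated* if there is a continuous invariant splitting $\mathbb C^d=E^+\oplus E^-$, with $\dim E^+=k$, such that some iterate expands every unit vector of $E^+(\theta)$ more than every unit vector of $E^-(\theta)$. This condition is open. It implies that $\lambda_k>\lambda_{k+1}$ and that $L_k$ is continuous at $A$. The Oseledets splitting is *trivial or dominated* if $A$ is $k$-dominated whenever $\lambda_k>\lambda_{k+1}$.

It is natural to ask whether a gap can be stable without domination. In the $C^0$ topology it cannot. Following Mañé, Furman [F] and Bochi [Bo], Bochi and Viana [BV] proved that the exponents are continuous only at cocycles whose Oseledets splitting is trivial or dominated, and hence that such cocycles are generic. Their perturbations turn one subspace towards another along an orbit segment, and are not small in any smooth norm.

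The analytic case is different. For Diophantine $\omega$ the exponents are continuous everywhere [S, DK1]. With one frequency, Avila, Jitomirskaya and Sadel [AJS] obtained the generic dichotomy for complex cocycles by another mechanism: every gap can be made dominated by a perturbation. With more frequencies, topology can rule out domination altogether, as discussed by Duarte and Klein [DK2].

For smooth cocycles, what is known about discontinuity consists of examples. Wang and You [WY1, WY2] built one-frequency $SL(2,\mathbb R)$ cocycles at which the exponent is discontinuous in the $C^\infty$ topology. These were extended to Gevrey classes and to more frequency values in [GWYZ, LTY]; see also [XZ] for discontinuity in the energy. The examples of [WY1, WY2, GWYZ, LTY] are designed so that the stable and unstable directions have a very degenerate contact. To our knowledge, it has remained open whether the criterion of Bochi and Viana holds in a smooth topology.

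## 2. Our results

We assume throughout that $\nu\ge3$ and that, for some $\kappa>0$ and $\tau\ge1$,
$$\operatorname{dist}(\langle m,\omega\rangle,\mathbb Z)\ge\kappa|m|^{-\tau}\quad\text{for all }m\in\mathbb Z^\nu\setminus\{0\}.\tag{DC}$$
The letter $G$ stands for $GL(d,\mathbb C)$ or $SL(d,\mathbb C)$.

**Theorem 2.1 (Main result).** *Suppose that $A\in C^\infty(\mathbb T^\nu,G)$ has a gap $\gamma=\lambda_k-\lambda_{k+1}>0$ and is not $k$-dominated. Then every neighbourhood of $A$ in $C^\infty(\mathbb T^\nu,G)$ contains a cocycle $B$ with*
$$L_k(B)\le L_k(A)-\frac{4^{-\nu}}{50}\,\gamma .$$

**Theorem 2.2.** *Let $1\le r\le\infty$.*

1. *A $C^\infty$ cocycle is a continuity point of $(\lambda_1,\dots,\lambda_d)$ in $C^r(\mathbb T^\nu,G)$ if and only if its Oseledets splitting is trivial or dominated.*
2. *The Oseledets splitting is trivial or dominated for a residual set of cocycles in $C^r(\mathbb T^\nu,G)$.*

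Write $s_1\ge\dots\ge s_d$ for singular values. The degree of a map $\mathbb T^3\to SL(2,\mathbb C)$ is defined by retracting onto $SU(2)\cong S^3$.

**Corollary 2.3.** *Let $A$ belong to the residual set of Theorem 2.2.*

1. *For every $j$, $\frac1n\log s_j(A^n(\theta))\to\lambda_j$ uniformly in $\theta$.*
2. *If $\nu=3$, $G=SL(2,\mathbb C)$ and $A$ has odd degree, then $\lambda_1=0$.*

Thus zero exponents are generic in some whole homotopy classes of smooth cocycles.

*Remark.* Theorem 2.1 is false for $SL(2,\mathbb R)$. Herman's cocycle [H], the rotation by $2\pi\theta_1$ composed with a constant hyperbolic diagonal matrix, has a positive exponent and is not dominated. It is monotonic, so its exponent varies smoothly under real perturbations [AK]. By Theorem 2.1, complex perturbations make it jump. We prove nothing here about real perturbations, or about $\nu=2$.

## 3. Outline of the paper

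Section 4 fixes the notation, and Section 5 explains the mechanism on a model. Section 6 deduces the results from a list of assumptions, which say that a nearby cocycle has a very flat resonance. Section 7 proves these assumptions. Both sections use the estimates for polynomials in Appendix A and the growth estimates in Appendix B.

## 4. Notation, assumptions and basics

### 4.1. Diophantine vectors

By (DC), $\operatorname{dist}(n\omega,0)\ge\kappa|n|^{-\tau}$ for $n\ne0$. Moreover, with $\sigma=\nu+\tau+1$ and $\rho$ small,
$$\text{every orbit segment of length at least }\rho^{-\sigma}\text{ meets every ball of radius }\rho/2.\tag{4.1}$$
Indeed, take a bump function of integral one supported in the ball. By Fourier expansion, its Birkhoff sums of length $n$ equal $n+O(\rho^{-\nu-\tau})$.

### 4.2. Basic notation

Fix $A,k,\gamma$ as in Theorem 2.1, and write $L_j=L_j(A)$. We use two known results.

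By Furman's theorem [F] and submultiplicativity, for every $\varepsilon>0$ there is $C_\varepsilon$ such that all $B$ in a $C^0$-neighbourhood of $A$ satisfy
$$\|\wedge^jB^n(\theta)\|\le C_\varepsilon e^{n(L_j+\varepsilon)}\quad\text{for all }j,n,\theta.\tag{4.2}$$

By Bochi and Gourmelon [BG], a cocycle is $k$-dominated if and only if $s_{k+1}(A^n(\theta))/s_k(A^n(\theta))$ decays exponentially, uniformly in $\theta$. (Apply their theorem to the underlying real cocycle. The splitting is unique, hence complex.)

Let $M=(M_n)$ be a finite sequence of $d\times d$ matrices. We call the indices *sites* and regard all entries as independent complex variables. The closed polydisc of radius $\delta$ around $M$ is $\mathbb D(M,\delta)$. For an interval $I$ of sites, $M_I$ is the product with later sites on the left. With $e=e_1\wedge\dots\wedge e_k$, set
$$N_I=\|\wedge^kM_I\|,\qquad g_I=\frac{s_{k+1}(M_I)}{s_k(M_I)},\qquad P_I=e^*(\wedge^kM_I)e .$$
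The second singular value of $\wedge^kM_I$ is $N_Ig_I$, and
$$N_I^2\,g_I=\|\wedge^{k+1}M_I\|\,\|\wedge^{k-1}M_I\|.\tag{4.3}$$

The minor $P_I$ is affine in each variable. Given an entry $z$ at an interior site of $I$, we write $\partial=\partial/\partial z$ and
$$D_I=P_I/\partial P_I .$$
Then $D_I-z$ does not depend on $z$. For $\Gamma\ge2$, a polynomial is *$\Gamma$-regular at $M$* if it has no zero in $\mathbb D(M,1/\Gamma)$.

### 4.3. Conventions used in the construction

We fix an order of smoothness $R\ge2$, and let an integer $X$ tend to infinity. Constants $c,C>0$ may change from line to line, but never depend on $X$. If $Y=Y(X)\to\infty$, then $Y^{-\infty}$ denotes a quantity which, for every fixed $a$, is at most $Y^{-a}$ when $X$ is large.

A sequence is *admissible* if, for some $\theta$, each $M_n$ is within $1/X$ of $A(\theta+n\omega)$. Unless stated otherwise, matrices lie in a fixed compact neighbourhood of $A(\mathbb T^\nu)$ in $GL(d,\mathbb C)$.

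Two elementary facts are used repeatedly.

*Cauchy estimates.* Suppose that the entries of $M(x)$, $x\in\mathbb R^\nu$, have derivatives up to order $R$ bounded by $C$. Let $H$ be holomorphic, with $|H|\le\varepsilon$ on $\mathbb D(M(0),1/\Gamma)$. Then the derivatives of $H(M(x))$ up to order $R$ are at most $\Gamma^C\varepsilon$ for $|x|\le c/\Gamma$. Adding a constant of size $\delta\le c/\Gamma$ to $M(x)$ changes them by at most $\Gamma^C\varepsilon\delta$. The constants do not depend on the number of variables.

*Realization.* Suppose that we are given $\rho$-separated points of $\mathbb T^\nu$, and at each of them a matrix polynomial of degree less than $R$ with coefficients at most $\beta$. Using bump functions, we can add these polynomials to a cocycle near the respective points by a perturbation of $C^R$-norm at most $C\beta\rho^{-R}$. Varying a potential separately at the points of a finite orbit is an idea used, for instance, by Chan [Ch].

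## 5. Ideas and sketch of the proof

### 5.1. A model example

Let $f$ be a smooth complex function near $0\in\mathbb R^\nu$, let $\ell\in\mathbb C^\nu$, and let $b\ne0$ be extremely small. Consider
$$f(x)+\frac{b}{h+\ell\cdot x}=f(x)+\sum_{i\ge0}\frac{b}{h^{i+1}}(-\ell\cdot x)^i .$$
Given $m\ge1$ and $\mu\in\mathbb C\setminus\{0\}$, choose $h$ with $h^{m+1}=(-1)^mb/\mu$. Then $h$ is small, the terms of degree less than $m$ are $O(h)$, and the term of degree $m$ is $\mu(\ell\cdot x)^m$.

Powers of linear forms span all homogeneous polynomials. Finitely many such poles, each much weaker than the preceding one, can therefore cancel the Taylor coefficients of $f$ in increasing order of degree. Over $\mathbb R$ the sign of $\mu$ could not be chosen freely for odd $m$. This is where complex entries are needed.

### 5.2. Sketch of the construction

A zero of $P_I$ means that a $k$-plane coming from the past meets a $(d-k)$-plane coming from the future. We call this a resonance. A gap without domination produces one after a small perturbation. A resonance imposes two real conditions on the phase, so for $\nu\ge3$ it persists along a curve, and we get as many copies of it as we like.

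We place these copies on one orbit. The first plays the role of $f$, and each of the others contributes a pole as in the model. The result is a resonance at which $D_I$ vanishes to order $R$.

From there we follow the idea of Wang and You [WY1] that a flat contact can be turned into an exact one on a set of phases. As in [Bo], cancellation along a tower of definite measure then lowers $L_k$.

## 6. Proof of Main Theorem

### 6.1. List of assumptions

For every $R\ge2$ and all large $X$, Section 7 provides a smooth cocycle $B$, a number $Y\ge X$, a phase $\theta_*$, an interval $I=[-m_-,m_+]$ and an entry $z$ at the site $0$. With $M(\theta)=(B(\theta+n\omega))_n$, they satisfy the following.

- **(A1)** $\|B-A\|_{C^R}\to0$ as $X\to\infty$.
- **(A2)** $|I|\le Y$, and $\partial P_I$ is $Y$-regular at $M(\theta_*)$.
- **(A3)** There are intervals $J^-\subset[-m_-,-1]$ and $J^+\subset[1,m_+]$ such that $g_{J^\pm}=Y^{-\infty}$ on $\mathbb D(M(\theta_*),1/Y)$.
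- **(A4)** The function $\theta\mapsto D_I(M(\theta))$ and its derivatives of order less than $R$ vanish at $\theta_*$.

### 6.2. Proof of the main result

Fix an integer $r\ge1$, and set $R=\lceil\sigma\tau r\rceil+r+1$. It suffices to construct smooth perturbations which tend to $A$ in $C^r$.

By (A2) and Lemma A.2, $|D_I|\le Y^C$ on $\mathbb D(M(\theta_*),1/2Y)$. By (A4) and the Cauchy estimates, there is $C_1\ge1$ with the following property. Set $\rho=Y^{-C_1-2}$. For every constant sequence $w$ with entries at most $\rho^R$, the function $f(\theta)=D_I(M(\theta)+w)$ satisfies
$$\|f\|_{C^r(\mathcal B(\theta_*,\rho))}\le Y^{C_1}\rho^{R-r},\tag{6.1}$$
where $\mathcal B$ denotes a ball.

#### 6.2.1. A tower of definite measure

Let $T=\lceil\rho^{-\sigma}\rceil$ and $\rho_1=cT^{-\tau}$. We take $c$ so small that $\rho_1\le\rho/4$ and the points $n\omega$, $|n|\le T$, are $2\rho_1$-separated.

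Choose a maximal family of points $y_1,\dots,y_p\in\mathcal B(\theta_*,\rho/2)$ such that all the balls $\mathcal B(y_i+n\omega,\rho_1)$, $|n|\le T$, are disjoint. By maximality, every point of $\mathcal B(\theta_*,\rho/2)$ is within $2\rho_1$ of some $y_i+n\omega$ with $|n|\le2T$. By (4.1), the balls $\mathcal B(y_i+n\omega,2\rho_1)$ with $|n|\le3T$ therefore cover the torus. Hence the set $U=\bigcup_i\mathcal B(y_i,\rho_1/2)$ has measure
$$|U|\ge4^{-\nu}/(7T).\tag{6.2}$$
Take a smooth function $\chi$, equal to $1$ on $U$ and supported in $\bigcup_i\mathcal B(y_i,\rho_1)$, with $\|\chi\|_{C^r}\le C\rho^{-\sigma\tau r}$.

#### 6.2.2. Making the resonance exact

Set $\Gamma=T^3\rho^{-R}$, so that $\Gamma\le Y^C$. By Lemma A.1 and Fubini's theorem, there are a sequence $w=(w_n)_{|n|\le T}$ with entries at most $\rho^R$, and a set $U'\subset U$ with $|U'|\ge|U|/2$, such that
$$\partial P_{[-T,T]},\quad\partial P_{[-m_-,T]},\quad P_{[1,T]},\quad P_{[-T,-1]}$$
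are $\Gamma$-regular at $M(\theta)+w$ for all $\theta\in U'$.

Let $f_T(\theta)=D_{[-T,T]}(M(\theta)+w)$. Apply Lemma A.3 first with $J^+$ and then with $J^-$. By (A3),
$$|D_{[-T,T]}-D_I|\le\Gamma^CY^{-\infty}=Y^{-\infty}$$
on $\mathbb D(M(\theta)+w,1/2\Gamma)$, for $\theta\in U'$. Thus $f_T-f$ has $C^r$-norm $Y^{-\infty}$ on the $c/\Gamma$-neighbourhood of $U'$.

Let $\psi$ be a smooth function supported in this neighbourhood, equal to $1$ on $U'$, with $\|\psi\|_{C^r}\le C\Gamma^r$. Let $E$ be the matrix unit corresponding to the entry $z$, and define
$$\widetilde B=B+\sum_{|n|\le T}w_n\,\chi(\cdot-n\omega)-\chi\,\big(f+\psi(f_T-f)\big)E .$$
By (6.1) and the choice of $R$,
$$\|\widetilde B-B\|_{C^r}\le C\rho^{-\sigma\tau r}\big(Y^{C_1}\rho^{R-r}+Y^{-\infty}\big)\to0 .$$
For $\theta\in U'$, the sequence $(\widetilde B(\theta+n\omega))_{|n|\le T}$ is $M(\theta)+w$ with $z$ replaced by $z-f_T(\theta)$. For this sequence, $P_{[-T,T]}=0$.

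#### 6.2.3. The loss of exponent

Fix $\theta\in U'$. Let $G_-,G_0,G_+$ be the $k$-th exterior powers of the products of $\widetilde B$ over the sites $[-T,-1]$, $\{0\}$ and $[1,T]$. By Lemma A.2, $|e^*G_\pm e|\ge\Gamma^{-C}\|G_\pm\|$. Write
$$G_\pm=\frac{(G_\pm e)(e^*G_\pm)}{e^*G_\pm e}+E_\pm .$$
The entries of $E_\pm$ are $2\times2$ minors of $G_\pm$ divided by $e^*G_\pm e$, so $\|E_\pm\|\le\Gamma^Cs_2(G_\pm)$. Since $e^*G_+G_0G_-e=0$, the product of the two rank one terms with $G_0$ between them vanishes. Consequently
$$\|G_+G_0G_-\|\le\Gamma^C\big(s_2(G_+)\|G_-\|+\|G_+\|s_2(G_-)\big).$$

Let $\varepsilon=4^{-\nu}\gamma/1000$. We have $L_{k+1}+L_{k-1}=2L_k-\gamma$, so (4.2) and (4.3) give
$$s_2(G_\pm)\le\big(s_1(G_\pm)s_2(G_\pm)\big)^{1/2}\le C_\varepsilon e^{T(L_k+\varepsilon-\gamma/2)}.$$
It follows that
$$\|G_+G_0G_-\|\le\Gamma^Ce^{(2T+1)(L_k+\varepsilon)-T\gamma/2}.\tag{6.3}$$

A typical orbit visits $U'$ with frequency $|U'|$, and successive visits are more than $2T$ steps apart. Use (6.3) on the window of length $2T+1$ around each visit, and (4.2) between the windows. As $\log\Gamma=O(\log T)$, (6.2) yields
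$$L_k(\widetilde B)\le L_k+\varepsilon-|U'|\Big(\frac{T\gamma}2-C\log\Gamma\Big)\le L_k+\varepsilon-\frac{4^{-\nu}\gamma}{42}\le L_k-\frac{4^{-\nu}\gamma}{45}.$$
If $G=SL(d,\mathbb C)$, multiply $\widetilde B$ by $(\det\widetilde B)^{-1/d}$. This changes both the cocycle and $L_k$ by $o(1)$. Theorem 2.1 follows. ∎

### 6.3. Proof of the remaining statements

*Proof of Theorem 2.2.* The "only if" part of (1) is Theorem 2.1. Conversely, suppose that the Oseledets splitting of $A$ is trivial or dominated. Then $L_j$ is continuous at $A$ when $j$ is $0$, $d$ or the index of a gap. Between two consecutive such indices, $j\mapsto L_j(A)$ is affine, while $j\mapsto L_j(B)$ is concave for every $B$. So every $L_j$ is lower semicontinuous at $A$, hence continuous.

For (2), a generic $A$ is a continuity point of all the semicontinuous functions $L_k$, and does not lie on the boundary of any of the open sets of $k$-dominated cocycles. Suppose that such an $A$ has a gap $\gamma$ at $k$ and is not $k$-dominated. Then all nearby cocycles have a gap of at least $\gamma/2$ and are not $k$-dominated. Applying Theorem 2.1 to the smooth ones contradicts the continuity of $L_k$ at $A$. ∎

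*Proof of Corollary 2.3.* If $j$ is $d$ or the index of a gap, then $\log\|\wedge^jA^n\|$ differs by a bounded amount from a Birkhoff sum of a continuous function. So $\frac1n\log\|\wedge^jA^n\|\to L_j$ uniformly. For the other $j$, (4.2) gives the upper bound and concavity in $j$ gives the lower bound. This proves (1).

For (2), we show that a dominated cocycle has even degree. Let $u(\theta)\in\mathbb{CP}^1$ be a continuous invariant line. Lifting the homotopy $u(\theta+t\omega)$ gives a null-homotopic map $S:\mathbb T^3\to SU(2)$ with $S(\theta)u(\theta)=u(\theta+\omega)$. Then $S^{-1}A$ is triangular with respect to $u\oplus u^\perp$. It is therefore homotopic to a unitary map which acts by some $\zeta(\theta)\in S^1$ on $u(\theta)$, and by $\overline{\zeta(\theta)}$ on $u(\theta)^\perp$. This map factors through $S^1\times\mathbb{CP}^1\to SU(2)$, which is generically two-to-one and so has even degree. ∎

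## 7. Proof of assumptions

Let $K_m$ be the dimension of the space of homogeneous polynomials of degree $m$ in $\nu$ variables, and let $K=K_1+\dots+K_{R-1}$. Every sequence below is admissible.

### 7.1. Creating a resonance

Set $\delta=X^{-\tau R-5}$. By Lemma B.3, some orbit of $A$ contains adjacent intervals $I',I''$, of total length at most $2X$, with
$$N_{I'\cup I''}\le X^{-1}\delta^{4k}N_{I'}N_{I''}.$$
Add $X$ sites on each side to obtain an interval $H$. Let $N=d^2|H|$, and let $\mathbb D$ be the polydisc of radius $\delta$ around this sequence.

Write $P_H=\eta\,(\wedge^kM_{I'\cup I''})\,\xi$, where the covector $\eta$ and the vector $\xi$ depend on the added sites. Fix the values at those sites. By Lemma A.2(a), varying the end sites of $I'$ and $I''$ makes $|P_H|$ at least $c\delta^{4k}N_{I'}N_{I''}\|\eta\|\|\xi\|$. This is more than twice its value when the entries in $I'\cup I''$ are unperturbed.

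Let $S=\max_{\mathbb D}|P_H|$. Starting from a maximum point, resetting the entries in $I'\cup I''$ thus changes $P_H$ by at least $S/2$. Hence some entry $z$ in $I'\cup I''$ satisfies
$$S':=\max_{\mathbb D}|\partial P_H|\ge S/(2N\delta).$$

Since $\partial P_H$ is affine in each variable, its partial derivatives are at most $S'/\delta$ on $\mathbb D$. So $|\partial P_H|\ge S'/2$ on some polydisc of radius $\delta/4N$ inside $\mathbb D$, and there $|D_H|\le4N\delta$. Take the centre of this polydisc and subtract $D_H$ from $z$. We obtain a sequence at which
$$P_H=0\quad\text{and}\quad\partial P_H\text{ is }X^C\text{-regular}.\tag{7.1}$$

Realize this sequence by a cocycle $B_1$ along the orbit of a phase $\theta_0$, numbering the sites so that $z$ sits at $0$. Consider
$$\varphi(x)=D_H\big((B_1(\theta_0+n\omega+x))_n\big).$$
By Lemma A.2, $\varphi$ has $C^2$-norm at most $X^C$ on a ball of radius $X^{-C}$. Adding a linear function of size $O(\delta)$ to $z$, we arrange that both singular values of $d\varphi(0):\mathbb R^\nu\to\mathbb C$ are at least $\delta$. Altogether, $\|B_1-A\|_{C^R}\le CX^{-4}$.

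Since $\nu\ge3$, there is a unit vector $u\in\ker d\varphi(0)$. The implicit function theorem gives, for $0\le t\le X^{-C}$, a zero of $\varphi$ of the form $tu+v$, with $v\perp u$ and $|v|\le t$. Take $K+1$ equally spaced values of $t$, starting at $0$, in an interval of length $X^{-C}$ with $C$ large. We get zeros $x_0=0,x_1,\dots,x_K$ such that:

- (7.1) holds along the orbit of each $\theta_0+x_j$;
- the points $\theta_0+x_j+n\omega$, for $0\le j\le K$ and $n\in H$, are $\rho$-separated, with $\rho=X^{-C}$.

### 7.2. Placing the copies on one orbit

By (4.1), there is an integer $Z_0$, with $10X\le Z_0\le X^C$, such that orbit segments of length $Z_0$ are $\rho^RX^{-4}$-dense. Set
$$Z_{j+1}=Z_j^4,\qquad Y_j=\exp(Z_j^2).$$
Choose $0=n_0<n_1<\dots<n_K$ with
$$3Z_j\le n_j-n_{j-1}\le4Z_j,\qquad\operatorname{dist}(n_j\omega,x_j)\le\rho^RX^{-4},$$
and let $H_j=H+n_j$.

The points $\theta_0+n\omega$, $n\in\bigcup_jH_j$, are $\rho/2$-separated. A perturbation of $C^R$-norm $O(X^{-4})$ therefore gives a cocycle $B_2$ whose sequence $M=(B_2(\theta_0+n\omega))_n$ coincides on $H_j$ with the $j$-th resonance. Denote the distinguished entry at $n_j$ by $z_j$, and write $\partial_j=\partial/\partial z_j$.

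Cut the space between $H_{j-1}$ and $H_j$ into two intervals $J_{j-1}^+$ and $J_j^-$, each of length at least $Z_j$. Attach intervals $J_0^-$ and $J_K^+$ of length $Z_{K+1}$ at the two ends. Set
$$I_j=J_j^-\cup H_j\cup J_j^+,\qquad\Omega_j=I_0\cup\dots\cup I_j .$$
Since $|\Omega_K|\le X^C$, we can fix $\beta=X^{-C}\le X^{-3}$ so that polynomials with coefficients at most $10\beta$, at all sites of $\Omega_K$, can be realized with $C^R$-norm at most $X^{-3}$.

By (7.1) and Lemma A.2, there is $\delta_1=X^{-C}\le\beta$ such that $|P_{H_j}/\partial_jP_{H_j}|\le\beta$ on $\mathbb D(M,\delta_1)$ for all $j$. By Lemma A.1, this polydisc contains a polydisc $\mathbb D_0=\mathbb D(M^0,X^{-C})$ at every point of which the following polynomials are $X^C$-regular: all $P_J$ with $J\subset\Omega_K$, and all $\partial_jP_J$ with $n_j$ interior to $J$.

Lemma B.2 now applies throughout $\mathbb D_0$. It gives $g_J\le\exp(-|J|/X)$ for each $J=J_j^\pm$, and hence
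$$g_{J_{j-1}^+},\ g_{J_j^-}=Y_{j-1}^{-\infty}\quad(1\le j\le K),\qquad g_{J_0^-},\ g_{J_K^+}=Y_K^{-\infty}.\tag{7.2}$$
It also gives $g=X^{-\infty}$ for the two parts of $H_j\setminus\{n_j\}$. Applying Lemma A.3 with each of these parts, we find that
$$q_j:=P_{I_j}/\partial_jP_{I_j}\quad\text{satisfies}\quad|q_j|\le2\beta\ \text{ on }\mathbb D_0.\tag{7.3}$$

### 7.3. Choosing the linear forms

Define
$$M^0_n(x)=M^0_n+B_2(\theta_0+n\omega+x)-B_2(\theta_0+n\omega).$$
Let $u_j\in\mathbb C^\nu$ be the gradient of $q_j(M^0(x))$ at $0$, so that $|u_j|\le X^C$.

Split $\{1,\dots,K\}$ into consecutive groups of sizes $K_1,\dots,K_{R-1}$, and write $m(j)=m$ on the $m$-th group. For vectors $\ell_j\in\mathbb C^\nu$ indexed by this group, consider the determinant of the forms $(\ell_j\cdot x)^m$ in the monomial basis. It is a non-zero homogeneous polynomial of degree $mK_m$ in the $\ell_j$. By Cauchy's estimate, its modulus is at least $c\beta^{mK_m}$ for some choice with $|\ell_j-u_j|\le\beta$. Fix such a choice. Then:

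$(*)$ Every homogeneous polynomial of degree $m$, with coefficients at most $\Lambda$, equals $\sum_{m(j)=m}\mu_j(\ell_j\cdot x)^m$ with $|\mu_j|\le X^C\Lambda$.

### 7.4. The inductive step

Set $D_j=P_{\Omega_j}/\partial_0P_{\Omega_j}$. We construct sequences $M^j(x)$ satisfying the following.

**Condition $(\mathcal C)_j$.** The sequence $M^j(x)$ is obtained from $M^0(x)$ by adding a constant with entries at most $j/Y_0$, and by adding affine functions with coefficients at most $4\beta$ to $z_1,\dots,z_j$. Moreover, $\partial_0P_{\Omega_j}$ is $Y_j$-regular at $M^j(0)$.

Condition $(\mathcal C)_0$ holds by Section 7.2.

**Lemma 7.1.** *Suppose that $(\mathcal C)_{j-1}$ holds. Let $m=m(j)$ and $Y_0^{-2}\le|\mu|\le Y_{j-1}^C$. Then there is $M^j(x)$ satisfying $(\mathcal C)_j$ such that all Taylor coefficients of degree at most $m$ of*
$$D_j(M^j(x))-D_{j-1}(M^{j-1}(x))-\mu(\ell_j\cdot x)^m$$
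*are at most $2/Y_0$.*

*Proof.* Write $Y=Y_{j-1}$, $P=P_{\Omega_j}$ and $\Delta=P\,\partial_0\partial_jP-\partial_0P\,\partial_jP$. We have the identity
$$D_j=D'+\frac bq,\qquad D'=\frac{\partial_jP}{\partial_0\partial_jP},\qquad q=\frac{\partial_0P}{\partial_0\partial_jP},\qquad b=\frac{\Delta}{(\partial_0\partial_jP)^2}.\tag{7.4}$$
The functions $D'$, $b$ and $q-z_j$ do not depend on $z_j$.

*Regularization.* By Lemma A.2, $|D_{j-1}|\le Y^C$ on $\mathbb D(M^{j-1}(0),1/2Y)$. Adding a constant of size $Y^{-C}$ to $M^{j-1}(x)$, with $C$ large, thus changes the Taylor coefficients of $D_{j-1}$ of degree less than $R$ by at most $1/Y$. By Lemmas A.1 and A.4, we can choose this constant so that the resulting sequence $M'(x)$ has $\Delta$, $\partial_0P$ and $\partial_0\partial_jP$ all $Y^C$-regular at $M'(0)$. The variables in $J_{j-1}^+\cup I_j$ are still well inside $\mathbb D_0$, so (7.2) and (7.3) remain available.

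*Comparison.* Apply Lemma A.3 twice with $J_{j-1}^+$, and its mirror image once with $J_j^-$. On a polydisc of radius $Y^{-C}$ around $M'(0)$, we get
$$D'-D_{j-1}=Y^{-\infty},\qquad D_j-D'=Y^{-\infty},\qquad q-q_j=Y^{-\infty}.\tag{7.5}$$
In particular $|q|\le3\beta$ and $b=q(D_j-D')=Y^{-\infty}$. By the Cauchy estimates, the gradient of $q(M'(x))$ at $0$ is within $\beta$ of $u_j$.

Let $b_0=b(M'(0))$. Lemma A.4, applied with the interval from $H_0$ to $H_j$, gives
$$Y^{-CZ_j}\le|b_0|\le Y^{-\infty}.$$
A $\Gamma$-regular polynomial of degree $n$ varies by a factor of at most $2$ on the polydisc of radius $c/(n\Gamma)$, as one sees by factoring it on lines. Apply this to $\Delta$ and $\partial_0\partial_jP$. It follows that the derivatives of $b(M'(x))$ at $0$, up to order $R$, are at most $Y^C|b_0|$.

*Tuning.* Choose $h\in\mathbb C$ with $h^{m+1}=(-1)^mb_0/\mu$. Then
$$Y^{-CZ_j}\le|h|\le Y^{-\infty}.$$
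Define $M^j(x)$ by adding to $z_j$ the affine function for which
$$q(M^j(x))=h+\ell_j\cdot x+O(|x|^2).$$
Its coefficients are at most $4\beta$. The functions $D'$ and $b$ are unchanged, and the higher derivatives of $q$ are at most $Y^C$.

Expanding $1/q$ in a geometric series, we see that the part of $b/q$ of degree $i\le m$ is
$$\frac{b_0}{h^{i+1}}(-\ell_j\cdot x)^i+O\big(Y^C|b_0||h|^{-i}\big),$$
where the error is measured on coefficients. For $i<m$, this is $O(Y^C|\mu||h|)=Y^{-\infty}$. For $i=m$, it is $\mu(\ell_j\cdot x)^m+Y^{-\infty}$. Together with (7.4) and (7.5), this proves the statement about Taylor coefficients.

Finally, $\partial_0P=q\,\partial_0\partial_jP$. The second factor does not depend on $z_j$. The first equals $h$ at $M^j(0)$, and is $Y^C$-Lipschitz on a polydisc of radius $Y^{-C}$. So $\partial_0P$ has no zero within $|h|Y^{-C}$ of $M^j(0)$. Since
$$|h|Y^{-C}\ge\exp(-CZ_jZ_{j-1}^2)=\exp(-CZ_j^{3/2})>1/Y_j,$$
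Condition $(\mathcal C)_j$ holds. ∎

### 7.5. Proving (A1)–(A4)

We treat the groups $m=1,\dots,R-1$ in turn. Suppose that the $m$-th group starts at $j+1$. By $(\mathcal C)_j$, the degree $m$ part of $D_j(M^j(x))$ has coefficients at most $Y_j^C$. Use $(*)$ to write its negative as $\sum\mu_i(\ell_i\cdot x)^m$, and replace any $\mu_i$ of modulus less than $Y_0^{-2}$ by $Y_0^{-2}$. Apply Lemma 7.1 successively with these $\mu_i$.

After this group, the coefficients of degree $m$ are at most $X^C/Y_0$. Each later step changes them by at most $2/Y_0$. The constant term starts at most $2\beta$, by (7.3), and also changes by at most $2/Y_0$ per step.

Hence the Taylor polynomial of $D_K(M^K(x))$ of degree $R-1$ has coefficients at most $3\beta$. Subtract this polynomial from $z_0$. Then $D_K$ vanishes to order $R$, while $\partial_0P_{\Omega_K}$ is unchanged.

At each site, we have added to $B_2$ a polynomial with coefficients at most $10\beta$. Realize these polynomials by a cocycle $B$, and set
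$$\theta_*=\theta_0,\quad I=\Omega_K,\quad z=z_0,\quad Y=Y_K,\quad J^-=J_0^-,\quad J^+=J_K^+ .$$
Then (A1) follows from the choice of $\beta$, (A2) from $(\mathcal C)_K$, and (A3) from (7.2). We have just arranged (A4). ∎

## Appendix A. Abstract estimates for polynomials

The first lemma is a fractional moment estimate, in the spirit of Aizenman and Molchanov [AM].

**Lemma A.1.** *Let $F\not\equiv0$ be a polynomial in $N$ complex variables, of degree at most two in each. Let $w$ be uniformly distributed in a polydisc of radius $\delta$. Then $F$ has a zero in $\mathbb D(w,\varepsilon)$ with probability at most $CN\sqrt{\varepsilon/\delta}$, where $C$ is absolute.*

*In particular, given $p$ such polynomials, every polydisc of radius $\delta$ contains one of radius $c\delta/(pN)^2$ on which none of them vanishes.*

*Proof.* We may assume that the polydisc is the unit one and that $N\sqrt\varepsilon$ is small. A quadratic polynomial $f$ in one variable is a product of two affine factors. By Cauchy–Schwarz, $\mathbb E|f|^{-1/2}\le C|f_i|^{-1/2}$ for each of its coefficients $f_i$.

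Let $S$ be a set of variables, and fix all the others. Let $\|F\|_S$ be the largest modulus of a coefficient of the resulting polynomial. Integrating one variable at a time gives
$$\mathbb E\,(\|F\|_S/|F|)^{1/2}\le C^{|S|}.$$
If a multi-index $\alpha$ has support $S$, then $|\partial^\alpha F(w)|/\alpha!\le3^{|S|}\|F\|_S$. There are $2^{|S|}$ relevant multi-indices with this support. Therefore
$$\mathbb E\sum_{\alpha\ne0}\Big(\frac{\varepsilon^{|\alpha|}|\partial^\alpha F(w)|}{\alpha!\,|F(w)|}\Big)^{1/2}\le(1+C\sqrt\varepsilon)^N-1\le2CN\sqrt\varepsilon .$$
If $F$ has a zero in $\mathbb D(w,\varepsilon)$, the sum is at least one, by Taylor's formula. Markov's inequality finishes the proof. ∎

**Lemma A.2.** *(a) Let $F=Q_p(\wedge^kW_p)Q_{p-1}\cdots(\wedge^kW_1)Q_0$, where $Q_0$ is a vector, $Q_p$ is a covector, and the other $Q_i$ are operators on $\wedge^k\mathbb C^d$. On any polydisc of radius $\delta$ in the variables $W_1,\dots,W_p$,*
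$$\max|F|\ge c\,\delta^{kp}\prod\|Q_i\|,\qquad c=c(d,p).$$

*(b) Let $I$ be cut into a bounded number of intervals $I_i$. Let $F$ be $P_I$, or its derivative with respect to entries at one or two distinct, non-adjacent interior sites, each of which forms one of the $I_i$. Then $F\not\equiv0$ and $|F|\le C\prod N_{I_i}$. If $F$ is $\Gamma$-regular at $M$, then*
$$|F(M)|\ge\Gamma^{-C}\prod N_{I_i}.$$

*In particular, if $\partial P_I$ is $\Gamma$-regular at $M$, then $|D_I|\le\Gamma^C$ on $\mathbb D(M,1/2\Gamma)$.*

*Proof.* (a) The polynomial $F$ is homogeneous of degree $kp$. Apply Cauchy's estimate to its leading coefficient on a line through the centre. This gives $\max|F|\ge\delta^{kp}|F(W)|$ for every $W$ with entries at most one. Up to sign, each matrix unit on $\wedge^k\mathbb C^d$ is the exterior power of a partial permutation matrix. So we can make $|F(W)|$ equal to the product of the largest entries of the $Q_i$.

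(b) The upper bound is immediate. For the rest, take as variables $W_i$ the matrices at the end sites of the undifferentiated intervals. Removing end sites changes $N_{I_i}$ by a bounded factor.

At a differentiated site, $\|\partial\wedge^kM_n\|\ge c$. Indeed, deleting a row and a column of $M_n$ leaves a matrix of rank at least $d-2\ge k-1$, and $M_n$ ranges over a compact set. Hence $\prod\|Q_i\|\ge c\prod N_{I_i}$, and (a) applies.

If $F$ has no zero on the polydisc, factoring it on lines shows that $\max|F|\le2^{kp}|F(M)|$. ∎

**Lemma A.3.** *Let $I_1,I_2$ be intervals with the same left endpoint. Suppose that both contain the site of $z$ in their interior, and contain an interval $J$ to the right of that site. Let $F_i$ be $P_{I_i}$, or its derivative with respect to an entry at an interior site to the right of $J$. If $\partial F_1$ and $\partial F_2$ are $\Gamma$-regular at $M$, then at $M$*
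$$\Big|\frac{F_1}{\partial F_1}-\frac{F_2}{\partial F_2}\Big|\le\Gamma^Cg_J .$$
*The same holds with left and right exchanged.*

*Proof.* Write $F_i=\eta_i(\wedge^kM_J)\xi$, where only $\xi$ depends on $z$. Cut $I_i$ at the ends of $J$ and around the differentiated sites. Let $\Xi$ be the product of the norms $N$ over the pieces to the left of $J$, and $\Theta_i$ the product over those to the right. Then $\|\xi\|,\|\partial\xi\|\le C\Xi$ and $\|\eta_i\|\le C\Theta_i$. By Lemma A.2,
$$|\partial F_i|\ge\Gamma^{-C}\Theta_iN_J\Xi .$$
The expression $F_1\partial F_2-F_2\partial F_1$ is the $2\times2$ determinant obtained by pairing $\wedge^kM_J$ with $\eta_1,\eta_2$ and $\xi,\partial\xi$. The two largest singular values of $\wedge^kM_J$ have product $N_J^2g_J$. So this determinant is at most $CN_J^2g_J\Theta_1\Theta_2\Xi^2$, and it remains to divide. ∎

**Lemma A.4.** *Let $I'\subset I$, and let $z_0,z_1$ be entries at two sites of $I'$, at distance at least four from each other and from the ends of $I'$. Set $P=P_I$ and $\Delta=P\,\partial_0\partial_1P-\partial_0P\,\partial_1P$. Then $\Delta\not\equiv0$. If $\Delta$ and $\partial_0\partial_1P$ are $\Gamma$-regular at $M$, then*
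$$|\Delta|/|\partial_0\partial_1P|^2\ge\Gamma^{-C|I'|}\quad\text{at }M.$$

*Proof.* Freeze the sites outside $I'$, and write $P=\eta(\wedge^kM_{I'})\xi$. Both $\xi$ and $\eta$ are non-zero and decomposable. We construct a sequence $W$ on $I'$ with entries at most one.

At the two end sites, use unitary matrices taking $\xi$ to $\|\xi\|e$ and $\eta$ to $\|\eta\|e^*$. Next to each marked site, use permutation matrices which bring the marked entry to position $(k,k)$. Choose the other entries at the marked site so that the product over these three sites is the identity, except for the block
$$\begin{pmatrix}z_i&1\\1&0\end{pmatrix}$$
in rows and columns $k,k+1$. Use the identity at all other sites.

Then $P=\|\eta\|\|\xi\|(z_0z_1+1)$. Taking $z_0=z_1=0$ defines $W$, and $\Delta(W)=\|\eta\|^2\|\xi\|^2$.

The polynomial $t\mapsto\Delta(M+t(W-M))$ has degree at most $2k|I'|$, and no zero in $|t|\le c/\Gamma$. Hence $|\Delta(W)|\le(C\Gamma)^{2k|I'|}|\Delta(M)|$. Since $|\partial_0\partial_1P(M)|\le C^{|I'|}\|\eta\|\|\xi\|$, the estimate follows. ∎

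## Appendix B. Growth estimates

The first lemma combines (4.2) with the density of orbits, as in the work of Jitomirskaya and Mavi [JM]. The last one is a form of the avalanche principle [GS], proved with cones as in [AJS].

**Lemma B.1.** *Every admissible sequence of length at least $X$ contains an interval $I$ with $g_I=X^{-\infty}$.*

*Proof.* Fix $a>0$, and let $m=\lceil2a\gamma^{-1}\log X\rceil$. Choose $\varepsilon\le\gamma/5$, independent of $X$, such that $e^{m\varepsilon}\le X^{1/(2\sigma)}$ for large $X$. By the definition of $L_k$, some phase $\theta'$ has $\|\wedge^kA^m(\theta')\|\ge e^{mL_k}$.

By (4.1), the sequence contains an interval $I$ of length $m$ on which it is within $CX^{-1/\sigma}$ of $(A(\theta'+n\omega))_{0\le n<m}$. Expand the product in the differences, and apply (4.2) to the unperturbed factors. For every $j$, this gives
$$\|\wedge^jM_I-\wedge^jA^m(\theta')\|\le C'_\varepsilon\,mX^{-1/\sigma}e^{m(L_j+\varepsilon)}=o(e^{mL_j}).$$
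Thus $N_I\ge e^{mL_k}/2$. By (4.2) and (4.3), $g_I\le C''_\varepsilon e^{-m(\gamma-2\varepsilon)}\le X^{-a}$ for large $X$. ∎

**Lemma B.2.** *Fix $a>0$. Let $M$ be admissible on an interval $J$ with $|J|\ge X$, and suppose that*
$$N_{I'\cup I''}\ge X^{-a}N_{I'}N_{I''}\tag{B.1}$$
*for all adjacent intervals $I',I''\subset J$. Then $g_J=X^{-\infty}$ and $g_J\le\exp(-|J|/X)$. Condition (B.1) holds, for some fixed $a$, if every $P_I$ with $I\subset J$ is $X^C$-regular at $M$.*

*Proof.* By (4.3) and (B.1), $g_{I'\cup I''}\le X^{2a}g_{I'}g_{I''}$. Cut $J$ into $p=\lfloor|J|/X\rfloor$ pieces of length at least $X$. Cut each piece into at most three, one of which is the interval of Lemma B.1. As $g\le1$ always, we get $g_J\le(X^{6a}X^{-\infty})^p$, which gives both bounds. The last statement follows from Lemma A.2(b), since $N_I\ge|P_I|$. ∎

**Lemma B.3.** *For every $a>0$ and all large $X$, some orbit of $A$ contains adjacent intervals, of total length at most $2X$, for which (B.1) fails.*

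*Proof.* Suppose not, for some $a$ and arbitrarily large $X$. By Lemma B.2, $s_{k+1}/s_k\le\varepsilon$ for all the matrices $A^X(\theta)$, where $\varepsilon=X^{-\infty}$.

Fix $\theta$, and let $G_j$ be $\wedge^kA^X(\theta+jX\omega)$ divided by its norm. Then $G_j=u_jv_j^*+O(\varepsilon)$, where $u_j,v_j$ are its leading singular vectors. By (B.1), $|v_{j+1}^*u_j|\ge X^{-a}-O(\varepsilon)$.

Set $\rho=X^{-a}/2$. If a unit vector $w$ satisfies $|v_j^*w|\ge\rho$, then $\|G_jw\|\ge\rho$, and the direction of $G_jw$ is within $O(\varepsilon/\rho)$ of that of $u_j$. Its normalization therefore satisfies the same inequality with $j+1$ in place of $j$. By induction, $\|G_{n-1}\cdots G_0\|\ge\rho^n$. Now (4.3) gives
$$\frac{s_{k+1}(A^{nX}(\theta))}{s_k(A^{nX}(\theta))}\le(\varepsilon/\rho^2)^n\le2^{-n}$$
for all $\theta$ and $n$. By [BG], $A$ is $k$-dominated, contrary to our hypothesis. ∎
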